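# Bounded critical norm implies scattering for the three-dimensional nonlinear wave equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\partial_t^2u-\Delta u=\pm|u|^{p-1}u$ on $\mathbb R^3$ with $p>3$, $p\ne5$. We prove that every solution that stays bounded in the critical Sobolev space is global and scatters. No symmetry is assumed, and both signs are allowed. For the focusing equation this was previously known only for radial solutions.

## 1. Introduction

We study real solutions of
$$\Box u:=\partial_t^2u-\Delta u=F(u):=\iota|u|^{p-1}u,\qquad x\in\mathbb R^3,\quad p>3,\tag{1.1}$$
where $\iota=1$ is focusing and $\iota=-1$ is defocusing. Put
$$\alpha=\tfrac2{p-1},\quad s=\tfrac32-\alpha,\quad q=2(p-1),\quad \mathcal H^\sigma=\dot H^\sigma\times\dot H^{\sigma-1},\quad S(I)=L^q(I\times\mathbb R^3).$$
We write $\vec u=(u,\partial_tu)$. The critical space is $\mathcal H=\mathcal H^s$, and its norm is denoted by $\|\cdot\|$.

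**Theorem 1.** *Let $p>3$, $p\neq5$ and $\iota=\pm1$. For every $A<\infty$ there is $\Lambda(A)<\infty$ such that every solution on an interval $I$ with $\sup_I\|\vec u(t)\|\le A$ satisfies $\|u\|_{S(I)}\le\Lambda(A)$.*

*In particular, a solution with maximal lifespan $(T_-,T_+)$ either satisfies $\limsup_{t\to T_+}\|\vec u(t)\|=\infty$, or has $T_+=\infty$ and scatters in $\mathcal H$ as $t\to+\infty$. The same holds at $T_-$.*

The statement is false for $p=5$, $\iota=1$, because of the stationary solution $(1+|x|^2/3)^{-1/2}$.

### Previous results

The implication "bounded critical norm implies scattering" was known in the following cases.

| | radial data | general data |
|---|---|---|
| $3<p<5$, defocusing | Shen [S] | Dodson–Lawrie–Mendelson–Murphy [DLMM] |
| $3<p<5$, focusing | Shen [S] | open |
| $p>5$, defocusing | Kenig–Merle [KM] | Killip–Visan [KV], for odd integers $p$ |
| $p>5$, focusing | Duyckaerts–Kenig–Merle [DKM] | open |

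Dodson and Lawrie [DL] treated radial data for $p=3$. The authors of [DLMM] note that much of their argument applies to the focusing sign. The exception is their exclusion of solutions traveling at the speed of light, which uses a defocusing Morawetz estimate.

**What is new.** Theorem 1 settles both open entries, and covers all real $p>5$ in the defocusing case. In particular, it removes the radial assumption from the main theorem of [S] for both signs.

Some refinements are known for radial data only, and we do not extend them. Dodson [D] removed the a priori bound for $\iota=-1$, $3<p<5$. Duyckaerts and Roy [DR] replaced $\limsup$ by $\lim$ for $p>5$. Duyckaerts and Yang [DY] did the same for $p>3$, $p\ne5$, in a different critical norm.

### Method

Let $G$ be the group of unitary maps of $\mathcal H$ given by
$$g_{\lambda,y}(f_0,f_1)=\Big(\lambda^{-\alpha}f_0\big(\tfrac{\cdot-y}\lambda\big),\ \lambda^{-\alpha-1}f_1\big(\tfrac{\cdot-y}\lambda\big)\Big).$$
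A maximal solution has the *compactness property* if its whole trajectory lies in $G\mathcal K$ for some compact $\mathcal K\subset\mathcal H$. Following the Kenig–Merle method, Section 3 reduces Theorem 1 to a rigidity theorem.

**Theorem 2.** *For $p>3$, $p\ne5$ and $\iota=\pm1$, a maximal solution with the compactness property is zero.*

The proof has four steps.

1. Every such solution is, at large times, small outside some double light cone (Section 4). This one statement covers the self-similar and light-speed scenarios, for either sign.
2. Huygens' principle then gives finite energy (Section 5). The use of Huygens' principle in the forward and backward Duhamel formulas comes from [S, KV, DL, DLMM]. We implement it with the Lax–Phillips translation representation [LP].
3. The flux through null planes shows that the energy is positive. Virial identities then exclude every case except $\iota=1$, $p>5$ (Section 6).
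4. In that case the solution stays near a straight line. An invariant measure reduces the problem to Helmholtz equations. We conclude by adapting the classical proof of the absence of embedded eigenvalues [A], [H, §14.7] (Section 7).

## 2. Local theory

Let $L(t)$ be the free wave group and $\delta_hf=f(\cdot+h)-f$. For $\frac12<\sigma<\frac32$ put $d\mu_\sigma=|h|^{-2-2\sigma}dh$ on $\mathbb R^3$, so that
$$\|f\|_{\mathcal H^\sigma}^2\simeq\int\|\delta_hf\|_{\mathcal H^{1/2}}^2d\mu_\sigma.$$
On a time interval define
$$\|u\|_{W^\sigma}^2=\int\|\delta_hu\|^2_{L^4_{t,x}}d\mu_\sigma,\qquad \|u\|_{N^\sigma}^2=\int\|\delta_hu\|^2_{L^{4/3}_{t,x}}d\mu_\sigma,\qquad X=S\cap W^s.$$
The Strichartz estimates [GV, LS] and Littlewood–Paley theory give
$$\|\vec\phi\|_{L^\infty\mathcal H^{1/2}}+\|\phi\|_{L^4_{t,x}}\lesssim\|\vec\phi(t_0)\|_{\mathcal H^{1/2}}+\|\Box\phi\|_{L^{4/3}_{t,x}},\tag{2.1}$$
$$\|\vec\phi\|_{L^\infty\mathcal H^\sigma}+\|\phi\|_{W^\sigma}+\|\phi\|_{L^a_tL^b_x}\lesssim\|\vec\phi(t_0)\|_{\mathcal H^\sigma}+\|\Box\phi\|_{N^\sigma},\tag{2.2}$$
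where $\frac1a+\frac1b\le\frac12$, $b<\infty$ and $\frac1a+\frac3b=\frac32-\sigma$. The mean value theorem and Hölder's inequality give
$$\|\delta_hF(u)\|_{L^{4/3}}\lesssim\|u\|_S^{p-1}\|\delta_hu\|_{L^4},\qquad \|F(u)-F(v)\|_{N^s}\lesssim(\|u\|_X+\|v\|_X)^{p-1}\|u-v\|_X.$$

A *solution* satisfies Duhamel's formula, with $\vec u\in C(I;\mathcal H)$ and $u\in X(J)$ for compact $J\subset I$. This is the same class as in [S]. The usual contraction and subdivision arguments (cf. [LS, KM, S]) give the following standard facts.

**(L1)** Every datum in $\mathcal H$ has a unique maximal solution. If $\|u\|_{S([t_0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters. If $\|u\|_{S(I)}\le M$, then on $I$
$$\|\delta_h\vec u\|_{L^\infty\mathcal H^{1/2}}+\|\delta_hu\|_{L^4}\le C(M)\|\delta_h\vec u(t_0)\|_{\mathcal H^{1/2}}.\tag{2.3}$$
Hence all the norms of $u$ on the left of (2.2) are $\lesssim_M\|\vec u(t_0)\|_{\mathcal H^\sigma}$.

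**(L2)** There is $\delta_0>0$ such that, if $\|\vec u(t_0)\|\le\delta_0$, then $u$ is global, $\|u\|_{X(\mathbb R)}\lesssim\|\vec u(t_0)\|$, and $\sup_t\|\vec u(t)\|\le2\|\vec u(t_0)\|$.

**(L3)** Let $v_n$ be bounded in $X(J_n)$ and $\vec v_n$ be bounded in $C(J_n;\mathcal H)$, where $0\in J_n$. Suppose $\|\Box v_n-F(v_n)\|_{N^s(J_n)}\to0$ and $\|f_n-\vec v_n(0)\|\to0$. Then for large $n$ the solution $u_n$ with data $f_n$ exists on $J_n$, and
$$\|u_n-v_n\|_{X(J_n)}+\sup_{J_n}\|\vec u_n-\vec v_n\|\to0.$$

**(L4)** Two solutions whose data at time $t_0$ agree outside $\overline B(y,r)$ agree at time $t$ outside $\overline B(y,r+|t-t_0|)$.

We also need two elementary facts. First, with $\beta=\min(s,1)$, Sobolev embedding gives, for bounded $Q\subset\mathbb R^{1+3}$,
$$\|\delta_hu\|_{L^2(Q)}\le C_Q\min(1,|h|^\beta)\|u\|_{L^\infty\dot H^s}.\tag{2.4}$$
Second, if $f_n$ ranges in a compact subset of $\mathcal H$, then
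$$L(t_n)g_{\lambda_n,y_n}f_n\rightharpoonup0\quad\text{whenever}\quad|t_n|+|y_n|+|\log\lambda_n|\to\infty.\tag{2.5}$$
By density it suffices to check (2.5) for Fourier transforms in $C_c^\infty(\mathbb R^3\setminus\{0\})$. There it follows from frequency separation, dispersion or spatial decay.

## 3. Reduction to Theorem 2

This reduction is standard. We include a proof valid for both signs and all $p>3$. It removes one bubble, as in Bourgain's induction on energy [B].

**Lemma 3.1.** *Let $U$ be a solution on $J$ with $\|U\|_{S(J)}<\infty$. Let $w_n$ be solutions on intervals $0\in J_n\subset J$, with $\sup_n\|w_n\|_{S(J_n)}<\infty$ and $\vec w_n(0)\rightharpoonup0$. Then for large $n$ the solution $u_n$ with data $\vec U(0)+\vec w_n(0)$ exists on $J_n$, is bounded in $S(J_n)$, and satisfies*
$$\sup_{J_n}\Big|\|\vec u_n\|^2-\|\vec U\|^2-\|\vec w_n\|^2\Big|\to0.$$

*Proof.* Extend $w_n$ outside $J_n$ by the free flow. By (L1) and local compactness, a subsequence converges in $L^b_{\rm loc}$, for all $b<q$, to some $w\in X(\mathbb R)$. The limit has zero data and solves $\Box w=1_{J'}F(w)$ for an interval $J'$. By uniqueness $w=0$. Thus $w_n\to0$ in $L^b_{\rm loc}$.

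Let $e_n=F(U+w_n)-F(U)-F(w_n)$, and write $f^*=|f|+|f(\cdot+h)|$. Then
$$|\delta_he_n|\lesssim(U^*+w_n^*)^{p-2}\big(w_n^*|\delta_hU|+U^*|\delta_hw_n|\big).$$
Define $r\in(2,4)$ by $\frac1r=\frac14+\frac1q$. To prove $e_n\to0$ in $N^s(J_n)$, it suffices to show that $\|w_n^*\delta_hU\|_{L^r}$ and $\|U^*\delta_hw_n\|_{L^r}$ tend to zero in $L^2(d\mu_s)$.

The first tends to zero for each $h$ and is dominated by $C\|\delta_hU\|_{L^4}$. For the second, approximate $U$ in $S$ by a bounded function with bounded support $Q$. It remains to treat $\|\delta_{\pm h}w_n\|_{L^r(Q)}$, which tends to zero for each $h$. Interpolating (2.4) with $\|\delta_hw_n\|_{L^4}\lesssim|h|^{s-1/2}$ gives a majorant in $L^2(d\mu_s)$, because $0<s-\frac12<\beta$. So (L3) applies to $U+w_n$.

It remains to show that $\langle\vec U(t_n),\vec w_n(t_n)\rangle\to0$ for any $t_n\in J_n$. The set $\{L(-t)\vec U(t):t\in J\}$ is precompact, so it suffices to prove $L(-t_n)\vec w_n(t_n)\rightharpoonup0$. By Duhamel's formula we must show that
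$$\int_0^{t_n}\!\!\int F(w_n)\psi\to0$$
for Schwartz free waves $\psi$ with frequencies in a fixed annulus. The part $|t|>T$ is $\lesssim\|F(w_n)\|_{N^s}\|\psi\|_{L^4(|t|>T)}$, which is uniformly small for large $T$. The part $|t|\le T$ tends to zero, since $F(w_n)$ is bounded in $L^{q/p}$ and tends to zero in $L^1_{\rm loc}$. ∎

**Proof that Theorem 2 implies Theorem 1.** Let $\Lambda(A)\in[0,\infty]$ be the supremum of $\|u\|_{S(I)}$ over solutions with $\sup_I\|\vec u\|\le A$. Suppose $A_c=\sup\{A:\Lambda(A)<\infty\}$ is finite.

*Claim.* Let $u_n$ be solutions on $I_n=[a_n,b_n]\ni0$ with $\limsup_n\sup_{I_n}\|\vec u_n\|\le A_c$. Suppose their $S$ norms on both $[a_n,0]$ and $[0,b_n]$ tend to infinity. Then a subsequence of $\vec u_n(0)$ converges modulo $G$. The maximal solution issued from the limit has norm at most $A_c$ and scatters in neither direction.

To prove this, choose $b_n'$ with $\|u_n\|_{S([0,b_n'])}=1$. The refined Sobolev inequality [GMO] states that
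$$\|f\|_{L^q}\lesssim\||\nabla|^{s-1/2}f\|_{L^4}^{\alpha}\|f\|_{\dot B^{-\alpha}_{\infty,\infty}}^{1-\alpha}.$$
Also $\||\nabla|^{s-1/2}u_n\|_{L^4_{t,x}}\lesssim\|u_n\|_{W^s}\lesssim1$ on $[0,b_n']$. Hence $\|u_n(t_n)\|_{\dot B^{-\alpha}_{\infty,\infty}}\gtrsim1$ for some $t_n\in[0,b_n']$.

After translating, rescaling and passing to a subsequence, we may therefore assume $\vec u_n(0)\rightharpoonup f\neq0$. The original initial time becomes a time $\tau_n\le0$ with $\|u_n\|_{S([\tau_n,0])}\le1$.

Let $U$ and $w_n$ be the maximal solutions with data $f$ and $\vec u_n(0)-f$. By (L2), $m=\inf_t\|\vec U(t)\|>0$. Set $M=\Lambda\big((A_c^2-m^2/2)^{1/2}\big)<\infty$, and let $J\ni0$ be an interval with $\|U\|_{S(J)}<\infty$.

For large $n$, the solution $w_n$ exists on $J\cap I_n$ with $S$ norm at most $M+1$. Otherwise, along a subsequence, its $S$ norm would equal $M+1$ on some interval $0\in J_n\subset J\cap I_n$. Lemma 3.1 would give $\sup_{J_n}\|\vec w_n\|^2\le A_c^2-m^2+o(1)$, contradicting the definition of $M$.

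So Lemma 3.1 applies on $J\cap I_n$, and $u_n$ is bounded in $S(J\cap I_n)$. It follows that $U$ scatters in neither direction, and that each compact subinterval of its lifespan lies in $I_n$ for large $n$. For every $t$ in that lifespan,
$$\|\vec U(t)\|^2+\limsup_n\|\vec w_n(t)\|^2\le A_c^2.$$
The definition of $A_c$ forces $\sup_t\|\vec U(t)\|=A_c$. Then (L2) gives $\vec w_n(0)\to0$.

Finally, choose $\tau<0$ with $\|U\|_{S([\tau,0])}=2$. By (L3), $\tau_n\in[\tau,0]$ for large $n$, and a subsequence of $\vec u_n(\tau_n)$ converges to a point of the trajectory of $U$. This proves the claim.

A sequence as in the claim exists by the definition of $A_c$, and it produces a solution $U$. Applying the claim to time translates of $U$ shows that every sequence $\vec U(t_n)$ has a subsequence converging modulo $G$.

Hence there are finitely many points $f_i$ of the trajectory such that each $\vec U(t)$ has a $G$-image within $\delta_0/2$ of some $f_i$. Since $\|f_i\|>\delta_0$, no sequence of these images tends weakly to zero. By (2.5) they form a precompact set. So $U\neq0$ has the compactness property, contradicting Theorem 2. The second part of Theorem 1 follows from (L1). ∎

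## 4. Enclosing the solution in a double cone

From now on, suppose that a nonzero maximal solution has the compactness property. Let $\mathcal K$ be the closure of its normalized trajectory. By (L2), $0\notin\mathcal K$, and so $G\mathcal K$ is closed by (2.5).

Call a maximal solution with data in $G\mathcal K$ a *$\mathcal K$-solution*. By (L3), it remains in $G\mathcal K$, so we can write
$$\vec u(t)=g_{\lambda(t),x(t)}k(t),\qquad k(t)\in\mathcal K.$$
No continuity of the parameters is needed.

By compactness, there is $c_0>0$ such that the lifespan contains $[t-c_0\lambda(t),t+c_0\lambda(t)]$. Thus $\lambda(t)\to0$ at a finite endpoint, and (2.5) gives
$$L(-t)\vec u(t)\rightharpoonup0\quad\text{as }t\to T_\pm.\tag{4.1}$$
In particular no $\mathcal K$-solution scatters, and $\|f\|>\delta_0$ on $\mathcal K$.

Let $D(f;y,r)$ be the distance in $\mathcal H$ from $f$ to $C_c^\infty(B(y,r))^2$. Put $\varepsilon=\delta_0/4$, and fix $R$ with $D(f;0,R)<\varepsilon$ for all $f\in\mathcal K$. By (L2), (L4) and mollification,
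$$D\big(\vec u(t);x(t'),|t-t'|+R\lambda(t')\big)<2\varepsilon\quad\text{for all }t,t'.\tag{4.2}$$

**Lemma 4.1.** *There are $C_0>0$ and $0<\theta<1/C_0$ such that, if $f\in\mathcal K$ and $D(f;y,r)<2\varepsilon$, then*
$$r\ge1/C_0,\qquad|y|\le r+C_0,\qquad D(f;y,r-\theta)<3\varepsilon.$$

*Proof.* Suppose no $C_0$ gives the first two bounds. Then there are $f_n\to f$ in $\mathcal K$ and $k_n$ with $\|f_n-k_n\|<2\varepsilon$, whose supports shrink to a point or escape to infinity. Thus $k_n\rightharpoonup0$ and $\|f\|\le2\varepsilon$, a contradiction.

The map $g_{1-\theta/r,\ \theta y/r}$ sends pairs supported in $B(y,r)$ to pairs supported in $B(y,r-\theta)$. By the first two bounds, its parameters tend uniformly to $(1,0)$ as $\theta\to0$. For small $\theta$ it therefore moves each element of $\mathcal K$ by less than $\varepsilon$. ∎

Combining the lemma with (4.2) gives
$$|x(t)-x(t')|\le|t-t'|+R\lambda(t')+C_0\lambda(t).\tag{4.3}$$

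**Proposition 4.2.** *For every $\mathcal K$-solution there are times $t_-<t_0<t_+$ in its lifespan and $y\in\mathbb R^3$ such that*
$$D\big(\vec u(t_\pm);y,|t_\pm-t_0|\big)<\delta_0.$$

*Proof.* It suffices to find $t,t'$ with $|t-t'|>R\lambda(t')$ and
$$D\big(\vec u(t);x(t'),|t-t'|-R\lambda(t')\big)<\delta_0.\tag{4.4}$$
We then take $y=x(t')$, and $t_0$ between $t'$ and $t$ at distance $R\lambda(t')$ from $t'$.

*Case 1: $\lambda(t)/\lambda(t')$ is unbounded.* Choose $t,t'$ with $\theta\lambda(t)\ge2R\lambda(t')$. Lemma 4.1 allows us to reduce the radius in (4.2) by $\theta\lambda(t)$. This gives (4.4).

*Case 2: $0<\lambda_0\le\lambda(t)\le\lambda_1$.* Then $u$ is global. Normalize $\lambda(0)=1$ and $x(0)=0$. Call $c\in\mathbb R$ *good* if $D(\vec u(t);0,t-c)<\delta_0$ for some $t>\max(c,0)$.

By (4.2), $-R$ is good, and any number below a good number is good. We show that $c+\theta\lambda_0$ is good whenever $c$ is. It follows that $R$ is good, which is (4.4) with $t'=0$.

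Let $c$ be good. By (L2) and (L4), $u\in L^q(\{t>t_1,\ |x|>t-c\})$ for some $t_1$. Choose $t_n\to\infty$ with $k(t_n)\to f\in\mathcal K$, and set
$$y_n=-x(t_n)/\lambda(t_n),\qquad r_n=(t_n-c)/\lambda(t_n)\to\infty.$$
Along a subsequence, $|x-y_n|-r_n$ converges locally uniformly to a function $\rho(x)$. This function is either affine with unit gradient or identically $\pm\infty$.

The solutions with data $k(t_n)$ converge in $S([-c_0,c_0])$ to the solution $U$ with data $f$. Their $L^q$ norms on $\{|t|<c_0,\ |x-y_n|-r_n>t\}$ are tails of a convergent integral, so they tend to zero. Hence $U=0$ on $\{|t|<c_0,\ \rho(x)>t\}$, and $f=0$ on $\{\rho>0\}$.

Since $f\ne0$, the set $\{\rho<0\}$ is a half-space or all of $\mathbb R^3$. By translation, cutoff and mollification, $f$ is a limit of pairs in $C_c^\infty(\{\rho<0\})^2$. Each such pair is supported in $B(y_n,r_n)$ for large $n$. Therefore $D(k(t_n);y_n,r_n)\to0$. Lemma 4.1 now gives $D(\vec u(t_n);0,t_n-c-\theta\lambda_0)<3\varepsilon$ for large $n$. ∎

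## 5. Finite energy

### Exterior models

Translate the vertex $(t_0,y)$ of Proposition 4.2 to the origin. Choose $\kappa>0$ and $k_\pm\in C_c^\infty(B(0,|t_\pm|-\kappa))^2$ with $\|\vec u(t_\pm)-k_\pm\|<\delta_0$. Let $v_\pm$ be the small global solution with data $\vec u(t_\pm)-k_\pm$ at time $t_\pm$. Define
$$v=v_-\ \text{ for }t<t_-,\qquad v=u\ \text{ for }t_-\le t\le t_+,\qquad v=v_+\ \text{ for }t>t_+.$$
We call $v$ an *exterior model* of $u$. It belongs to $X(\mathbb R)$. By (L4), $u=v$ on $\{|x|>|t|-\kappa\}$ throughout the lifespan of $u$. Put
$$A_\pm=-\int_0^{T_\pm}L(-t)\big(0,F(v(t))\big)\,dt\in\mathcal H.$$

### The translation representation

For $f=(f_0,f_1)$, define $\mathcal Tf(c,\omega)$ on $\mathbb R\times S^2$ through its Fourier transform in $c$:
$$\widehat{\mathcal Tf}(\rho,\omega)=i\rho\big(\hat f_1(\rho\omega)+i\rho\hat f_0(\rho\omega)\big).$$
By Plancherel, $\|\mathcal Tf\|_{L^2(S^2;\dot H^{\sigma-1}(\mathbb R))}$ is a constant multiple of $\|f\|_{\mathcal H^\sigma}$. Indeed, the cross terms cancel under $(\rho,\omega)\mapsto(-\rho,-\omega)$.

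Let $\mathcal R\varphi(c,\omega)=\int_{x\cdot\omega=c}\varphi$ be the Radon transform. Since $L(t)$ multiplies $\widehat{\mathcal Tf}$ by $e^{it\rho}$,
$$\mathcal T[L(-t)(0,\varphi)](c,\omega)=\partial_c\mathcal R\varphi(c-t,\omega).\tag{5.1}$$
So a source at $(t,x)$ contributes only at $c=t+x\cdot\omega$.

The source $F(u)-F(v)$ is supported in $\{|x|\le|t|-\kappa\}$. Its future part contributes only to $c\ge\kappa$, and its past part only to $c\le-\kappa$. Duhamel's formula and (4.1) show that $\mathcal T\vec u(0)$ equals $\mathcal TA_+$ for $c<\kappa$ and equals $\mathcal TA_-$ for $c>-\kappa$.

Fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,-\kappa/2]$, $\chi=0$ on $[\kappa/2,\infty)$, and $\chi'<0$ in between. Then
$$\mathcal T\vec u(0)=\chi(c)\,\mathcal TA_++(1-\chi(c))\,\mathcal TA_-.\tag{5.2}$$

Indicators of half-lines are bounded multipliers on $\dot H^a(\mathbb R)$ for $|a|<\frac12$. This is the classical boundedness of the Hilbert transform on $L^2(|\rho|^{2a}d\rho)$. Since $\chi$ is an average of such indicators, it is also a bounded multiplier.

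**Proposition 5.1.** *The set $\mathcal K$ is bounded in $\mathcal H^\sigma$ for every $\frac12<\sigma<\frac12+\beta$.*

*Proof.* It suffices to prove a bound near each $f\in\mathcal K$. By (L3), the same vertex and the same $t_\pm,k_\pm$ work for all data in a neighborhood of $f$ in $\mathcal K$. The resulting models $v$ depend continuously on the data in $S(\mathbb R)$, and are bounded in $L^\infty\dot H^s$. By (L1), it suffices to bound the solutions at the time of the vertex, which we translate to $0$.

For $n\ge1$ put
$$d\nu_n=\min\big(|h|^{-2-2\sigma},\,n|h|^{-2-2s}\big)dh,\qquad \|f\|_n^2=\int\|\delta_hf\|^2_{\mathcal H^{1/2}}d\nu_n.$$
This norm is finite on $\mathcal H$. By Plancherel, uniformly in $n$,
$$\|f\|_n^2\simeq\int\min\big(|\xi|^{2\sigma-2},n|\xi|^{2s-2}\big)\big(|\xi\hat f_0|^2+|\hat f_1|^2\big)d\xi\simeq\inf_{f=f'+f''}\big(\|f'\|^2_{\mathcal H^\sigma}+n\|f''\|^2\big).$$
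Multiplication by $\chi$ is bounded on both $\dot H^{\sigma-1}(\mathbb R)$ and $\dot H^{s-1}(\mathbb R)$. It is therefore bounded on the corresponding sum spaces, uniformly in $n$. So (5.2), (2.1) and (2.3) give
$$\|\vec u(0)\|_n^2\le C\int\|\delta_hF(v)\|^2_{L^{4/3}}d\nu_n,\qquad\int\|\delta_hv\|_{L^4}^2d\nu_n\le C\big(\|\vec u(0)\|_n^2+1\big).$$
Here $C$ is uniform in $n$ and on the neighborhood. The term $1$ accounts for the fixed smooth pairs $k_\pm$.

Let $\eta>0$. After shrinking the neighborhood, we have $|v|^{p-1}\le V+M1_Q$, where $\|V\|_{L^2_{t,x}}\le\eta$, and where $M$ and the bounded set $Q$ are fixed. By (2.4),
$$\|\delta_hF(v)\|_{L^{4/3}}\le C\eta\|\delta_hv\|_{L^4}+C_\eta\min(1,|h|^\beta).$$
The last term lies in $L^2(d\mu_\sigma)$ exactly when $\frac12<\sigma<\frac12+\beta$. Thus
$$\|\vec u(0)\|_n^2\le C\eta^2\|\vec u(0)\|_n^2+C_\eta.$$
Choose $\eta$ small, absorb the first term, and let $n\to\infty$. ∎

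Since $\beta>\frac12$, interpolation shows that $\mathcal K$ is compact in $\mathcal H^1\cap\mathcal H$.

## 6. Positive energy and virial identities

Define
$$\mathcal L=\tfrac12(u_t^2-|\nabla u|^2)+\tfrac{\iota}{p+1}|u|^{p+1},\qquad e=u_t^2-\mathcal L,$$
$$m=-u_t\nabla u,\qquad \Theta_{jk}=\partial_ju\,\partial_ku+\delta_{jk}\mathcal L.$$
These are integrable for data in $\mathcal H^1\cap\mathcal H$, since $p+1$ lies between $6$ and $\frac32(p-1)$.

The exponent $\frac32-\frac5{2p}$ lies between $s$ and $1$. Hence (L1) gives $u\in L^p_{\rm loc}L^{2p}$, that is, $F(u)\in L^1_{\rm loc}L^2$. Mollification then justifies the conservation laws
$$\partial_te+\operatorname{div}m=0,\qquad\partial_tm_j+\partial_k\Theta_{jk}=0.\tag{6.1}$$
Let $E=\int e$ and $P=\int m$.

**Lemma 6.1.** *$E>0$ on $\mathcal K$.*

*Proof.* Take an exterior model $v$ with vertex at the origin. It has finite energy by (L1). For $\omega\in S^2$ put $Z_\omega=\partial_t+\omega\cdot\nabla$ and
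$$e_\omega=(e-\omega\cdot m)[v]=\tfrac12(Z_\omega v)^2+\tfrac12|\nabla_{\omega^\perp}v|^2-\tfrac\iota{p+1}|v|^{p+1}.$$
For $t\ge0$, the function $\chi(t-\omega\cdot x)$ is supported in $\{|x|\ge t-\kappa/2\}$. There $v$ solves (1.1), with no jump at $t_+$. So (6.1) gives
$$\frac d{dt}\int\chi(t-\omega\cdot x)\,e_\omega\,dx=\int\chi'(t-\omega\cdot x)(Z_\omega v)^2dx.$$
For $t\le0$ the same identity holds with $1-\chi$ in place of $\chi$.

We have $v\in L^q_{t,x}\cap L^\infty_tL^b_x$, where $b=\min(6,\frac32(p-1))<p+1<q$. Hence $\|v(t)\|_{L^{p+1}}\to0$ along sequences $t\to\pm\infty$. Integrating the two identities and adding gives
$$E-\omega\cdot P\ge\iint_{\mathbb R^{1+3}}|\chi'(t-\omega\cdot x)|(Z_\omega v)^2.$$

Suppose $E\le0$. Adding the inequalities for $\pm\omega$ shows that $Z_\omega v=0$ on the slab $|t-\omega\cdot x|<\kappa/2$. This slab is a union of complete lines in the direction $(1,\omega)$, and $v\in L^q$. So $v=0$ on it. As $\omega$ varies, the slabs cover $\{|t|<\kappa/2\}$. Hence $u=0$, a contradiction. ∎

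By compactness, $E\simeq1$ on $\mathcal K$. For a $\mathcal K$-solution, $E(\vec u(t))=\lambda(t)^{2s-2}E(k(t))$ is constant. Since $s\ne1$, the scale $\lambda(t)$ is bounded above and below. Therefore $u$ is global, and by (4.3),
$$\{\vec u(t,\cdot+x(t)):t\in\mathbb R\}\text{ is precompact in }\mathcal H^1\cap\mathcal H,\qquad|x(t)-x(t')|\le|t-t'|+C.\tag{6.2}$$

Put $\ell=P/E$. Take $\zeta\in C_c^\infty$ equal to $1$ on $B(0,2)$. Fix $t_0$, and write $z=x-x(t_0)$ and $\zeta_T=\zeta(z/T)$. By (6.1) and (6.2), the following hold as $T\to\infty$, uniformly in $t_0$ and in $|t-t_0|\le T$:
$$\begin{aligned}
\int\zeta_Tz\,e&=(x(t)-x(t_0))E+o(T),&\frac d{dt}\int\zeta_Tz\,e&=P+o(1),\\
\int\zeta_Tz_km_j&=(x(t)-x(t_0))_kP_j+o(T),&\frac d{dt}\int\zeta_Tz_km_j&=\int\Theta_{jk}+o(1),\\
\int\zeta_Tuu_t&=o(T),&\frac d{dt}\int\zeta_Tuu_t&=\int\big(u_t^2-|\nabla u|^2+\iota|u|^{p+1}\big)+o(1).
\end{aligned}$$
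The last line uses $\|\zeta_Tu\|_{L^2}=o(T)$, which follows from precompactness in $L^6$. The first line gives, with the same uniformity,
$$x(t)-x(t_0)=\ell(t-t_0)+o(T).\tag{6.3}$$

Write $[f]=\lim T_n^{-1}\int_0^{T_n}\!\int f\,dx\,dt$, along a sequence $T_n\to\infty$ for which all the averages below converge. Put $\Pi=[|u|^{p+1}]$. By compactness and (L3), $\int_t^{t+1}\!\int|u|^{p+1}$ is bounded below by a positive constant. So $\Pi>0$.

The second and third lines give $[\Theta_{jk}]=E\ell_j\ell_k$ and $[u_t^2-|\nabla u|^2]=-\iota\Pi$. Consequently
$$[\mathcal L]=-\iota\tfrac{p-1}{2(p+1)}\Pi,\qquad[u_t^2]=E+[\mathcal L],$$
$$[u_t\nabla u]=-E\ell,\qquad[\partial_ju\,\partial_ku]=E\ell_j\ell_k-\delta_{jk}[\mathcal L].$$
Substituting these into $[u_t^2-|\nabla u|^2]=-\iota\Pi$ yields
$$E(1-|\ell|^2)=\iota\,\frac{p-3}{p+1}\,\Pi.$$
If $\iota=-1$, then $|m|\le e$, so $|\ell|\le1$ and this identity is impossible. Hence $\iota=1$ and $|\ell|<1$. The same formulas then give
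$$\big[(u_t+\ell\cdot\nabla u)^2\big]=(1-|\ell|^2)\big(E(1-|\ell|^2)+[\mathcal L]\big)=(1-|\ell|^2)\frac{p-5}{2(p+1)}\,\Pi.\tag{6.4}$$
This is impossible for $p<5$. **Theorem 2 is now proved except when $\iota=1$ and $p>5$.**

## 7. The focusing supercritical case

Let $\iota=1$ and $p>5$. We will find a $\mathcal K$-solution for which the left side of (6.4) vanishes.

Fix a $\mathcal K$-solution $u$. Now $\beta=1$, so $\vec u$ is bounded in $\mathcal H^\sigma$ for each $\frac12<\sigma<\frac32$.

Replace $x(t)$ by its piecewise linear interpolation on a sufficiently coarse grid. This changes $x(t)$ by $O(1)$. By (6.3), the new $x(t)$ is $\gamma$-Lipschitz for some $\gamma<1$. Put $d(t,x)=|x-x(t)|$.

**Lemma 7.1.** *$|u(t,x)|\lesssim\langle d(t,x)\rangle^{-1}$.*

*Proof.* *Boundedness.* The precompact set in (6.2) has a finite $\delta_0$-net in $C_c^\infty(B(0,R'))^2$ for some $R'$. Choose $T_0$ with $\gamma T_0+R'<T_0-1$. For each $t_0$ we obtain an exterior model $v$ with vertex $(t_0,x(t_0))$, $t_\pm=t_0\pm T_0$ and $\kappa=1$.

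By compactness and (L1), each norm of $v$ on the left of (2.2) is bounded uniformly in $t_0$. In particular,
$$\|F(v)\|_{L^1L^2}\lesssim1,\qquad\|\nabla F(v)\|_{L^1L^2}\lesssim\|v\|^{p-1}_{L^{p-1}L^{12(p-1)}}\|v\|_{L^\infty\dot H^{5/4}}\lesssim1.$$
So $A_\pm$ are bounded in $\mathcal H^1\cap\mathcal H^2$. Since $\chi$ is a multiplier on $H^1(\mathbb R)$, (5.2) shows that $\vec u(t_0)$ is bounded there too.

It follows that $u$ is bounded and continuous. Moreover, (6.2) and the inequality $\|f\|_{L^\infty}^2\lesssim\|f\|_{\dot H^1}\|f\|_{\dot H^2}$ give
$$M(r):=\sup_{d\ge r}|u|\to0\quad\text{as }r\to\infty.$$

*A bound on light cones.* Fix $(t,x)$ and put $\phi(y)=u(t-|y|,x+y)$. The map
$$z(y)=x+y-x(t-|y|)$$
is the identity plus a $\gamma$-Lipschitz map, so it is a bi-Lipschitz bijection of $\mathbb R^3$. In particular it vanishes somewhere. Thus the backward light cone of $(t,x)$ contains a point $(t_0,x(t_0))$, and therefore lies in the region $\{|x'-x(t_0)|\ge|t'-t_0|\}$.

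Let $v$ be the model with this vertex. In that region, $u$ agrees with the solution of $\Box\tilde u=F(v)$ with data $\vec u(t_0)$. The linear energy flux inequality gives
$$\|\nabla\phi\|_{L^2}\lesssim\|\vec u(t_0)\|_{\mathcal H^1}+\|F(v)\|_{L^1L^2}\lesssim1.$$
Since $\phi$ vanishes at infinity, it is uniformly bounded in $L^6\cap L^\infty$. Hölder's inequality gives
$$\int_{|y|>r}\frac{|\phi|^p}{|y|}dy\lesssim r^{-1/2},\qquad\int\frac{|\phi|^b}{|y|}dy\lesssim_b1\quad(b>4).$$
As in [KV], the flux bound makes the Duhamel integral converge. By (4.1) and Kirchhoff's formula,
$$u(t,x)=\int\frac{F(\phi(y))}{4\pi|y|}\,dy.\tag{7.1}$$

*Decay.* If $d(t,x)\ge r$ and $|y|\le r/4$, then $|\phi(y)|\le M(r/2)$. Fix $0<\epsilon<p-5$. Splitting (7.1) at $|y|=r/4$ gives
$$M(r)\le CM(r/2)^{1+\epsilon}+Cr^{-1/2}.$$
For large $r$ the first term is at most $\frac12M(r/2)$. Hence $M(r)\lesssim\langle r\rangle^{-1/2}$.

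Suppose $M(r)\lesssim\langle r\rangle^{-a}$ with $a\ge\frac12$. Changing variables in (7.1) gives
$$|u(t,x)|\lesssim\int\frac{\langle z\rangle^{-pa}}{|z-(x-x(t))|}\,dz.$$
This yields the exponent $\min(pa-2,1)$, with an arbitrarily small loss if $pa=3$. Since $pa-2\ge a+\frac{p-5}2$, finitely many iterations give the exponent $1$. ∎

**Lemma 7.2.** *$x(t)=\ell t+O(1)$.*

*Proof.* Normalize $x(0)=0$, and define
$$H_\pm(c,\omega)=\int_{\pm t>0}\mathcal R[F(u(t))](c-t,\omega)\,dt.$$
The sum $H_++H_-=\int F(u(c-\omega\cdot y,y))\,dy$ is the integral of $F(u)$ over a null plane. These integrals converge absolutely and are bounded, by Lemma 7.1 and the bi-Lipschitz substitution $y\mapsto y-x(c-\omega\cdot y)$. They are continuous by dominated convergence.

By (4.1) and (5.1),
$$\mathcal T\vec u(0)=-\partial_cH_+=\partial_cH_-.$$
Thus $H_++H_-=\Gamma(\omega)$ is independent of $c$.

*Case 1: $\Gamma\not\equiv0$.* The function $c_\omega(t)=t+\omega\cdot x(t)$ has slope at least $1-\gamma$. Integrate $H_++H_-$ in $c$ from $0$ to $c_\omega(T)$, and use coordinates $(t,z)$ with $z=y-x(t)$.

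For fixed $z$, the range of $t$ is an interval whose endpoints differ from $0$ and $T$ by $O(|z|)$. Since $\int|z|\langle z\rangle^{-p}dz<\infty$, we obtain
$$\Gamma(\omega)\big(T+\omega\cdot x(T)\big)=Q(T)+O(1),\qquad Q(T)=\int_0^T\!\!\int F(u).$$
As $\Gamma\not\equiv0$, we have $|Q(T)|\gtrsim|T|$ for large $|T|$. So $\Gamma$ has the same strict sign at every $\omega$.

Divide by $\Gamma(\omega)$ and add the relations for $\pm\omega$. This shows that $Q(T)$ is linear in $T$ up to $O(1)$. The same is then true of each component of $x(T)$, and (6.3) identifies the slope as $\ell$.

*Case 2: $\Gamma\equiv0$.* This condition is invariant under spacetime translations. We claim that
$$\sup_t\int|x-x(t)|^2|\nabla_{t,x}u|^2dx<\infty.\tag{7.2}$$
It suffices to prove the bound at $t=0$ with uniform constants.

Put $H=H_-=-H_+$. Use the expression $-H_+$ for $c<1$ and the expression $H_-$ for $c>-1$. Each involves $F(u(t))$ only on $Y_t=\{|y|\ge|t|-1\}$. There $\langle d\rangle\gtrsim\langle y\rangle\gtrsim\langle t\rangle$. So Lemma 7.1 and the energy bound give
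$$\|\langle y\rangle F(u(t))\|_{L^2(Y_t)}+\|\langle y\rangle^2\nabla F(u(t))\|_{L^2(Y_t)}\lesssim\langle t\rangle^{3-p},$$
which is integrable in $t$.

By Plancherel and Hardy's inequality, $\|\mathcal R\varphi\|_{L^2(\mathbb R\times S^2)}\simeq\|\varphi\|_{\dot H^{-1}}\lesssim\||y|\varphi\|_{L^2}$. We also have
$$c\,\partial_c\mathcal R\varphi(c-t,\omega)=\mathcal R[(t+\omega\cdot y)\,\omega\cdot\nabla\varphi](c-t,\omega),\qquad(\omega\wedge\nabla_\omega)\mathcal R\varphi=\mathcal R[(y\wedge\nabla)\varphi].$$
Differentiate first, then restrict the integrands to $Y_t$ and apply Minkowski's inequality. This bounds $H$, $c\,\partial_cH$ and $\nabla_\omega H$ in $L^2(\mathbb R\times S^2)$.

Since $\mathcal T\vec u(0)=\partial_cH$, we have $\hat H(\rho,\omega)=\hat u_t(0,\rho\omega)+i\rho\hat u(0,\rho\omega)$. The functions $\hat H$, $\rho\partial_\rho\hat H$ and $\nabla_\omega\hat H$ are bounded in $L^2(d\rho\,d\omega)$.

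Equivalently, the functions $b_\pm=\hat u_t\pm i|\xi|\hat u$ have $\nabla b_\pm$ and $b_\pm/|\xi|$ bounded in $L^2(\mathbb R^3\setminus\{0\})$. A point has zero capacity, so $\hat u_t$ and $\xi\hat u$ are bounded in $H^1(\mathbb R^3)$. This proves (7.2).

By (7.2) and Lemma 7.1, $\int xe\,dx=Ex(t)+O(1)$. By (6.1), this integral has derivative $P$. The lemma follows. ∎

**Lemma 7.3 (Carleman estimate).** *Let $k>0$ and let $n\ge2$ be an integer. Suppose $\phi\in L^2(\mathbb R^3)$, $f=(\Delta+k^2)\phi$ and $\langle x\rangle^{n+1}f\in L^2$. Put $r=|x|$ and $B_n=r^{n-1}(1+r)^{n-2}$. Then*
$$\tfrac38n^3\int B_n|\phi|^2\le\int r^3(1+r)^2B_n|f|^2.$$

*Proof.* First let $\phi\in C_c^\infty$. Put
$$\rho=\log r,\qquad\psi=\rho+\log(1+e^\rho),\qquad h=\tfrac n2\psi,\qquad z=e^hr^{1/2}\phi.$$
Then $e^hr^{5/2}f=(\mathcal S+\mathcal A)z$, where
$$\mathcal S=\partial_\rho^2+\Delta_{S^2}-\tfrac14+h'^2+k^2e^{2\rho},\qquad\mathcal A=-2h'\partial_\rho-h''.$$
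Integration by parts in $L^2(d\rho\,d\omega)$ gives
$$\|(\mathcal S+\mathcal A)z\|_2^2\ge2\operatorname{Re}\langle\mathcal Sz,\mathcal Az\rangle=\int4h''|\partial_\rho z|^2+\big(4h'^2h''-h''''+4k^2e^{2\rho}h'\big)|z|^2.$$
Now $\psi'\ge1$, $\psi''=r/(1+r)^2$ and $\psi''''=\psi''(1-6\psi'')\le\psi''$. Hence $4h'^2h''-h''''\ge\frac38n^3\psi''$. Since $d\rho\,d\omega=r^{-3}dx$, this is the stated inequality. By density it holds for compactly supported $\phi\in H^2$.

In general, $\hat f=(k^2-|\xi|^2)\hat\phi\in H^{n+1}$. Its trace on $|\xi|=k$ vanishes, because $\hat\phi\in L^2$. Near this sphere we therefore have
$$\hat\phi(a\omega)=-\frac1{a+k}\int_0^1(\omega\cdot\nabla\hat f)\big((k+\vartheta(a-k))\omega\big)\,d\vartheta.$$
This is in $H^n$ near the sphere, by Minkowski's inequality and $\int_0^1\vartheta^{-1/2}d\vartheta<\infty$. Away from the sphere the symbol is elliptic. So $\langle x\rangle^n\phi$ and $\langle x\rangle^n\nabla\phi$ belong to $L^2$.

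Apply the inequality to $\zeta(x/T)\phi$ and let $T\to\infty$. The commutator terms tend to zero by this decay. ∎

**End of the proof of Theorem 2.** By Lemma 7.2, the closure $\Omega$ of $\{\vec u(t,\cdot+\ell t):t\in\mathbb R\}$ in $\mathcal H^1\cap\mathcal H$ is compact. Each $f\in\Omega$ generates a $\mathcal K$-solution $u_f$ with the same $E$ and $P$, and satisfies $|f_0(x)|\le C\langle x\rangle^{-1}$.

The maps $\Phi_tf=\vec u_f(t,\cdot+\ell t)$ form a continuous flow on $\Omega$. By the Krylov–Bogolyubov theorem, it has an invariant probability measure $\nu$. On $\Omega\times\mathbb R^3$ define
$$U=f_0(x),\qquad\phi=f_1(x)+\ell\cdot\nabla f_0(x),\qquad\psi=F'(U)\phi.$$
Along every orbit these satisfy, in distributions,
$$\partial_tU=\phi,\qquad\big((\partial_t-\ell\cdot\nabla)^2-\Delta\big)\phi=\psi.$$

Composition with $\Phi_t$ is a strongly continuous unitary group on $L^2(\Omega,\nu)$. By the spectral theorem, it is unitarily equivalent to multiplication by $e^{it\tau(y)}$ on a space $L^2(Y,\eta)$, with $\tau$ real. Apply this equivalence for each $x$, and denote the result by a tilde. Testing against a countable dense family of test functions gives, for almost every $y$,
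$$\tilde\phi=i\tau\tilde U,\qquad\big((i\tau-\ell\cdot\nabla)^2-\Delta\big)\tilde\phi=\tilde\psi.$$
In particular $\tilde\phi(y,\cdot)=0$ where $\tau(y)=0$.

Rotate so that $\ell=(\ell_1,0,0)$. Multiply $\tilde\phi$ and $\tilde\psi$ by $\exp\big(i\tau\ell_1x_1/(1-\ell_1^2)\big)$, and use $x_1/\sqrt{1-\ell_1^2}$ as the first coordinate. The equation becomes
$$-(\Delta+k^2)\tilde\phi=\tilde\psi,\qquad k^2=\tau^2/(1-\ell_1^2).$$

Let $\varrho(x)=\int_Y|\tilde\phi|^2d\eta=\int_\Omega|\phi|^2d\nu$. Then $\varrho\in L^1(\mathbb R^3)$. Since $|F'(U)|\lesssim\langle x\rangle^{-4}$, unitarity gives
$$\int_Y|\tilde\psi(y,x)|^2d\eta\le C(1+r)^{-8}\varrho(x).\tag{7.3}$$

We show by induction that $\int B_n\varrho<\infty$ for all $n\ge1$. For $n=1$ this holds because $B_1=(1+r)^{-1}$.

Suppose it holds for $n-1$. Since $B_{n-1}\simeq r^{2n-5}$ at infinity, (7.3) gives $\langle x\rangle^{n+1}\tilde\psi\in L^2(Y\times\mathbb R^3)$. So Lemma 7.3 applies for almost every $y$ with $\tau(y)\neq0$. Integrating in $y$ yields
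$$n^3\int B_n\varrho\le C\int(1+r)^{-3}B_n\varrho<\infty,$$
with $C$ independent of $n$. This completes the induction. Taking $n^3>C$ then gives $\varrho=0$.

Thus $\phi=0$ almost everywhere. By the invariance of $\nu$ and Fubini's theorem, some $f\in\Omega$ satisfies $\partial_tu_f+\ell\cdot\nabla u_f\equiv0$. This contradicts (6.4) for $u_f$, whose right side is positive when $p>5$. Theorems 2 and 1 are proved. ∎
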